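# Near-Logarithmic Approximation for $k$-Route Cuts, and Vertex Connectivity for Every $k$

Claude

*Autonomous unpublished manuscript*

**Abstract**

In the $k$-route cut problem, one deletes edges of minimum total weight from an undirected graph so that each of $r$ given pairs is left with fewer than $k$ disjoint paths. The paths are edge-disjoint in EC-kRC and vertex-disjoint in VC-kRC. For $k=1$ this is minimum multicut. For general weights, published polylogarithmic approximations that respect the threshold $k$ exactly cover only $k\le3$ for EC-kRC and $k\le2$ for VC-kRC.

We give an $O(\log r\log\log r)$-approximation for EC-kRC for every fixed $k$. This is within a $\log\log r$ factor of the ratio known for multicut. We also give an $O(k^3\log^2r)$-approximation for VC-kRC for all $k$, where polynomial dependence on $k$ is known to be necessary. Both algorithms are deterministic and run in time polynomial in the input size and $k$. Both are analyzed against the maximum $k$-route flow, and so yield approximate max-flow min-cut theorems. The edge-connectivity theorem is tight up to the $\log\log r$ factor for every fixed $k$.

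## 1 Introduction

The theorem of Garg, Vazirani and Yannakakis [GVY96], which builds on Leighton and Rao [LR99], says that $r$ source-sink pairs can be disconnected at a cost of $O(\log r)$ times the maximum multicommodity flow between them. The bound is tight. This paper concerns its fault-tolerant analogue.

An instance of *minimum $k$-route cut* consists of an undirected graph with edge weights $w_e\ge0$, pairs $(s_1,t_1),\dots,(s_r,t_r)$ of distinct vertices, and an integer $k\ge1$. A solution is a set of edges whose deletion leaves fewer than $k$ disjoint $s_i$–$t_i$ paths for every $i$. Disjoint means edge-disjoint in EC-kRC and internally vertex-disjoint in VC-kRC. We write $\mathsf{OPT}$ for the least weight of a solution.

The dual objects are Kishimoto's multiroute flows [Kis96]. A *$k$-route flow* assigns non-negative values to systems of $k$ disjoint paths joining a demand pair, so that the systems using an edge $e$ have total value at most $w_e$. Let $\mathsf{FLOW}$ be the largest possible sum of the values. Every solution meets every system, so $\mathsf{FLOW}\le\mathsf{OPT}$.

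The ratio $\mathsf{OPT}/\mathsf{FLOW}$ can be $\Omega(k\log r)$, already for EC-kRC. To see this, take a unit-weight multicut instance with gap $\Omega(\log r)$ and replace each edge by very many parallel copies. A $k$-route flow of value $f$ gives an ordinary flow of value $kf$, while a $k$-route cut becomes a multicut after at most $rk$ further deletions.

Upper bounds have been harder to obtain. For $k=2$, Chekuri and Khanna [CK08] gave the first polylogarithmic bound. It was improved by Barman and Chawla [BC10], by Chuzhoy, Makarychev, Vijayaraghavan and Zhou [CMVZ12], and by Guruganesh, Sanità and Swamy [GSS15], who reached $O(\log r\log\log r)$ for EC-kRC. Kolman and Scheideler [KS13] proved an $O(\log^4r)$ bound for $k=3$. For larger $k$, the results of [CMVZ12, GSS15] need unit weights or relax the threshold. We extend the best bound for $k=2$ to every fixed $k$.

| | Earlier work | This paper |
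|---|---|---|
| $k=2$ | $O(\log r\log\log r)$ [GSS15] | $O(\log r\log\log r)$ |
| $k=3$ | $O(\log^4r)$ [KS13] | $O(\log r\log\log r)$ |
| fixed $k\ge4$ | bi-criteria [CMVZ12] | $O(\log r\log\log r)$ |

Table 1: EC-kRC with general weights.

Less is known for VC-kRC. It was shown in [CMVZ12] that the problem is hard to approximate within $k^\epsilon$ for some $\epsilon>0$. Building on Laekhanukit [Lae14], Minzer and Zheng [MZ24] raised this to $k^{1/3-\epsilon}$ for large $k$, under randomized reductions. The bi-criteria algorithm of [CMVZ12] doubles the threshold and takes time $n^{O(k)}$. Its ratio grows with the largest number $d$ of pairs that share a terminal. Without relaxing the threshold, the only bound we know of for general $k$ is $O(kr)$, obtained by treating the pairs one at a time.

| | Earlier work | This paper |
|---|---|---|
| $k=2$ | $O(\log^{1.5}r)$ [CMVZ12] | no improvement |
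| arbitrary $k$, threshold $k$ | $O(kr)$ [CMVZ12] | $O(k^3\log^2r)$ |
| arbitrary $k$, threshold $2k$ | $O(dk\log^{2.5}r\log\log r)$ in time $n^{O(k)}$ [CMVZ12] | $O(k^2\min\{d,k\}\log^2r)$ in polynomial time, with threshold $k$ |

Table 2: VC-kRC.

**Other Related Work** When all pairs share a source, Bruhn et al. [BČH+08] give a $2(k-1)$-approximation for unit weights. Kolman and Scheideler [KS12] give an approximate duality theorem for general weights, with gap $2^{O(k)}\log^2r$. Even with a single pair, approximating either version is at least as hard as approximating Densest Subgraph, up to a polynomial loss [CMVZ12, GSS15].

### Our results and techniques

**Theorem 1.1** *There is a polynomial-time algorithm that finds a solution to EC-kRC of weight at most $k^{O(k)}\log r\log\log r\cdot\mathsf{FLOW}$.*

**Theorem 1.2** *There is a polynomial-time algorithm that finds a solution to VC-kRC of weight $O(k^3\log^2r)\cdot\mathsf{FLOW}$.*

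We do not know how to remove the $\log\log r$ factor or the exponential dependence on $k$ from Theorem 1.1. Nor do we know whether it extends to vertex connectivity.

The obstacle to divide-and-conquer is that a $k$-route cut leaves up to $k-1$ elements between its two sides. Paths can leave one side and return, so the sides are not independent instances. We deal with this in three steps.

First, the connections that one side offers between its boundary nodes can be reduced only $\mathrm{poly}(k)$ times. They are encoded by the minors of a small matrix, and each reduction lowers the transcendence degree of its entries.

Second, we make cuts in decreasing order of price. A later deletion on the far side of an earlier cut can then be charged to that cut. These two steps give Theorem 1.2.

Third, suppose that an edge cut separates a pair joined by $k-1$ very short paths. Then, for all other pairs, each side of the cut behaves almost like a single vertex. This lets us recurse with an error that does not grow with the depth of the recursion. Pairs without such short paths are passed to the problem with threshold $k-1$. This gives Theorem 1.1.

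Several ingredients come from earlier work. Representing disjoint paths by minors goes back to Lindström [Lin73] and Ingleton and Piff [IP73], and was applied to cut problems by Kratsch and Wahlström [KW12]. Trading deleted weight against surviving elements at a fixed price appears in [CMVZ12]. The harmonic thresholds in Section 4 adapt Seymour's region growing [Sey95, ENRS00], which [GSS15] brought to $k$-route cuts. Controlling boundary sizes during recursive splitting is familiar from treewidth algorithms [RS95].

**Organization** Section 2 develops the tools and the algorithmic framework common to both results. Theorem 1.2 is proved in Section 3 and Theorem 1.1 in Section 4.

## 2 Preliminaries

Logarithms are to base 2. We treat $r\ge4$ as an upper bound on the number of pairs.

Subdivide each edge $e$ by a new node, which we also call the edge $e$. Deleting an edge then means deleting a node. Let $G$ be the subdivided graph, and let $H$ denote the graph that remains at a given moment of the algorithm. In EC-kRC we call the original vertices *rigid*. In VC-kRC no node is rigid.

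A *$q$-system* for $(s,t)$ is a set of $q$ paths from $s$ to $t$, no two of which share a non-rigid node other than $s$ and $t$. A pair is *alive* if it has a $k$-system in $H$, and *dead* otherwise.

A *separation* of a graph is a partition $(S,Z,T)$ of its nodes in which $Z$ has no rigid node and no node of $S$ is adjacent to a node of $T$. Its *order* is $|Z|$. By Menger's theorem, a pair is dead exactly when some separation of order less than $k$ has one of its terminals in $S$ and the other in $T$.

A *cut* for $(s,t)$ in $H$ is a partition $(X,S,Z,T)$ of the nodes of $H$ such that $X$ consists of edges, $(S,Z,T)$ is a separation of $H\setminus X$, $s\in S$ and $t\in T$. When nodes are deleted from $H$, we drop them from all cuts and separations.

**The Linear Program.** Call lengths $x_e\ge0$ *feasible* if every $k$-system of every pair has total length at least 1. The *volume* of a node set $U$ is $\mathrm{vol}(U)=\sum_{e\in U}w_ex_e$, and $\mathcal V$ denotes the volume of the whole graph.

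By LP duality, the least $\mathcal V$ over feasible $x$ equals $\mathsf{FLOW}$. An optimal $x$ can be found in polynomial time, with minimum-cost flow as the separation oracle. We assume $\mathcal V>0$, since otherwise deleting all edges of positive length is a solution of weight zero.

**Lemma 2.1** *Let $x$ be feasible and let $(s,t)$ be alive in $G$. We can efficiently find $\Delta>0$ and, for every* level *$\theta\in[0,\Delta)$, a cut $(X_\theta,S_\theta,Y_\theta,T_\theta)$ for $(s,t)$ in $G$, such that:*

- *(a) $\int_0^\Delta(k-|Y_\theta|)\,d\theta\ge1$;*
- *(b) each edge $e$ lies in $X_\theta$ for a set of levels of measure at most $x_e$;*
- *(c) if $\theta<\theta'$, then $X_\theta\cap T_{\theta'}=\emptyset$ and $X_{\theta'}\cap S_\theta=\emptyset$.*

*The cut is constant on each of polynomially many half-open intervals.*

**Proof:** Put $x_v=0$ on original vertices. A shortest $k$-system is a minimum-cost flow of value $k$, with unit capacities on the non-rigid nodes other than $s,t$. Dualizing these capacities gives numbers $y_v\ge0$, zero on the uncapacitated nodes, such that
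$$k\Delta-\sum_vy_v\ge1,$$
where $\Delta$ is the $s$–$t$ distance under the node lengths $x+y$.

Let $a(v)$ be the distance from $s$ to $v$, not counting the length of $v$ itself. Place $v$ in

- $T_\theta$ if $\theta<a(v)$;
- $X_\theta$ if $a(v)\le\theta<a(v)+x_v$;
- $Y_\theta$ if $a(v)+x_v\le\theta<a(v)+x_v+y_v$;
- $S_\theta$ otherwise.

Adjacent nodes $u,v$ satisfy $a(v)\le a(u)+x_u+y_u$, so this is a cut. Since $\int|Y_\theta|\,d\theta\le\sum_vy_v$, property (a) holds. The other claims are immediate. □

We call these the *original cuts* of the pair. Our algorithms handle all levels in one interval together.

**Gadgets.** A *gadget* in $H$ is a pair $(W,I)$ of disjoint node sets such that $|W|<k$, no node of $W$ is rigid, and all neighbors of $I$ lie in $I\cup W$. A separation $(S,Z,T)$ of order less than $k$ gives two gadgets, $(Z,S)$ and $(Z,T)$. They remain gadgets under later deletions.

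We may designate one node $h\in W$ as a *hub*, or designate none. Let $A,B\subseteq W$ be disjoint, with $h\in A$ if there is a hub. Consider $A$–$B$ paths whose inner nodes form a non-empty subset of $I$. Let $\rho(A,B)$ be the largest number of such paths that share no non-rigid node other than the hub.

**Lemma 2.2** *Fix a gadget $(W,I)$ and a choice of hub. Let $I=I_0\supseteq I_1\supseteq\dots\supseteq I_n$ be obtained by deleting edges, and let $\rho_i$ be defined with $I_i$ in place of $I$. For any sets $A_i,B_i$ as above,*
$$\sum_{i=1}^n\big(\rho_{i-1}(A_i,B_i)-\rho_i(A_i,B_i)\big)\le2k^2.$$

**Proof:** Replace each rigid node of $I$ by $k$ twins. Create one source for each node of $W$, except that the hub gets $k$ sources, and create one sink for each node of $W$. Then $\rho(A,B)$ is the largest number of node-disjoint paths through $I$ from the sources of $A$ to the sinks of $B$.

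Define three matrices: $P$ (sources by $I$), $N$ ($I$ by $I$), and $Q$ ($I$ by sinks). An entry is zero if the corresponding nodes are not adjacent. All other entries are distinct indeterminates. Let
$$M=P(\mathrm{Id}-N)^{-1}Q.$$
This matrix has at most $2k^2$ entries, each a formal power series over $\mathbb Q$. For equally large sets $A'$ of sources and $B'$ of sinks, the Schur complement formula gives
$$\det M[A',B']\cdot\det(\mathrm{Id}-N)=\pm\det\begin{pmatrix}\mathrm{Id}-N&Q[I,B']\\P[A',I]&0\end{pmatrix}.$$

A non-zero term on the right corresponds to $|A'|$ disjoint paths from $A'$ to $B'$, together with a cover of the remaining nodes of $I$ by cycles and fixed points. Distinct terms have distinct monomials, so none cancel. Hence the minor is non-zero exactly when such paths exist, and $\rho(A,B)$ is the rank of the corresponding submatrix of $M$.

Let $\tau$ be the largest number of algebraically independent elements in the ring generated over $\mathbb Q$ by the entries of $M$. Then $0\le\tau\le2k^2$. Deleting a node of $I$ sets its indeterminates to zero. This is a homomorphism $\phi$ from the old ring onto the new one, so $\tau$ does not increase.

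Suppose that the deletion lowers some $\rho(A,B)$. Then $\phi(g)=0$ for some minor $g\ne0$. Take $f_1,\dots,f_\ell$ in the old ring whose images are algebraically independent. We claim that $g,f_1,\dots,f_\ell$ are algebraically independent. If they satisfied a non-zero polynomial, we could cancel powers of $g$, since the ring is a domain, until the polynomial had a term free of $g$. Applying $\phi$ would then give a non-trivial relation among the $\phi(f_i)$. This proves the claim, so $\tau$ strictly decreases.

Finally, carry out the deletions one edge at a time. Each lowers $\rho(A_i,B_i)$ by at most one, and whenever it does so, $\tau$ drops. □

The next lemma removes from a cut all of its edges inside a gadget.

**Lemma 2.3** *Let $(W,I)$ be a gadget in $H$, and let $(X,S,Z,T)$ be a cut for $(s,t)$ in $H$. Suppose that $X\cap W=\emptyset$, that $s,t\notin I$, and that at most one of $s,t$ lies in $W$. Put $A=W\cap S$ and $B=W\cap T$. If a terminal lies in $W$, make it the hub, exchanging the roles of $S$ and $T$ if it is $t$. Let $\delta$ be the decrease in $\rho(A,B)$ caused by deleting $X\cap I$.*

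*Then we can efficiently find a cut $(X\setminus I,S',Z',T')$ with $|Z'|\le|Z|+\delta$ that agrees with the given cut outside $I\cup W$.*

**Proof:** No node of $A$ is adjacent to a node of $B$. Every $A$–$B$ path through $I\setminus X$ meets $Z\cap I$, so in $H$ we have $\rho(A,B)\le|Z\cap I|+\delta$.

By Menger's theorem, some set $Z^*$ of $\rho(A,B)$ non-rigid nodes, not containing the hub, meets every $A$–$B$ path in $H[I\cup A\cup B]$. Put $Z'=(Z\setminus I)\cup Z^*$. A node of $I\setminus Z^*$ goes to $S'$ if it is reachable from $A\setminus Z^*$ in $H[I\cup A\cup B]\setminus Z^*$, and to $T'$ otherwise. All remaining nodes keep their places. Since $I$ has no neighbors outside $I\cup W$, the result is a cut with the stated properties. □

**Algorithmic Framework** Both algorithms use a procedure that we call a *sweep*. It runs through prices $C_p=C_0/2^p$ for $p=0,\dots,m$, and uses positive thresholds $u_0\ge\dots\ge u_{m-1}$.

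Each pair in the sweep keeps a set of levels, and one cut at each of these levels. At price $C$, the *value* of a cut $(X,S,Z,T)$ is
$$|Z|+w(X)/C.$$
Levels of value at least $k$ are discarded at once, as are dead pairs. So deleting the set $X$ of any retained cut kills the pair and costs less than $kC$.

The *deficiency* of a pair is the integral of $k$ minus the value over its retained levels. Its *load* is the integral of $w(X)$ over those levels. A pair with positive deficiency has at least one cut.

The sweep grows a binary tree of node sets, called *bags*, from a root bag $R$. A bag $U$ is split by a separation $(S,Z,T)$ of the whole graph $H$ into the children $U\cap S$ and $U\cap T$. For bags descending from $U\cap S$, we call $S$ the *near side* and $(Z,T)$ the *far gadget* of this split. The symmetric terms apply to $U\cap T$.

Each pair is attached to a leaf, initially $R$. We require the following of the initial cuts:

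$(*)$ The cut $(X,S,Z,T)$ at level $\theta$ satisfies $X\subseteq X_\theta\cap R$, and it agrees with the original cut on the surviving nodes of the pair's bag.

---

**Input**: a root bag $R$, and pairs with cuts satisfying $(*)$.

For each stage $p=0,\dots,m-1$, set $C=C_p$ and repeat Steps 1 and 2 until neither applies. Step 1 has priority.

1. **Cleaning.** Suppose that a cut of a pair with bag $U$ has $X\not\subseteq U$. Choose a split of this sweep above $U$ whose far gadget $(W,I)$ meets $X$.
   - (a) If there is an edge $e\in X\cap W$, move it from $X$ to $Z$ when $w_e\ge C$, and delete it from $H$ otherwise.
   - (b) If there is none, compute $\delta$ as in Lemma 2.3. When $\delta\le w(X\cap I)/C$, replace the cut by the one from that lemma. Otherwise delete $X\cap I$ from $H$.
2. **Splitting.** Suppose that a pair with bag $U$ has load at least $u_p$. Choose a retained level with at least half of the load on each side of it, and let $(X,S,Z,T)$ be its cut. Delete $X$ and split $U$ by $(S,Z,T)$. Kill each pair of $U$ that has both terminals in $Z$, using any of its cuts. Attach every other alive pair of $U$ to the child whose side contains one of its terminals.

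After the last stage:

3. Set $C=C_m$, and kill each remaining pair using any of its cuts.

---

Figure 1: The sweep.

The steps are well defined as long as all deficiencies are positive. An alive pair cannot have one terminal in $S$ and the other in $T$, so its new bag is unique. Its terminals never lie in the set $I$ of a far gadget, and at most one of them lies in $W$. Thus Lemma 2.3 applies. A node of $X$ outside $U$ belongs to some far gadget of the sweep, because $X\subseteq R$.

Cleaning only shrinks $X$ and only reassigns nodes outside the pair's bag, so $(*)$ is preserved. Each cleaning step shrinks some $X$ and each split kills a pair. The running time is therefore polynomial.

**Theorem 2.4** *A sweep has the following properties.*

- *(a) Deficiencies do not decrease during a stage. When stage $p$ ends, each decreases by at most $u_p/C_p$.*
- *(b) If $U$ is split in stage $p$, then $\mathrm{vol}(U)\ge u_p$, and $\mathrm{vol}(U\setminus U')\ge u_p/2$ for both children $U'$.*
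- *(c) Steps 1 and 2 delete total weight at most $O(k^3)$ times the sum of the prices at which splits are made. Step 3 deletes weight at most $kC_m$ per pair.*

**Proof:** (a) No operation within a stage increases a value. Halving the price increases the value of a cut by $w(X)/C_p$. At that moment every load is below $u_p$.

(b) When Step 2 is applied, all sets $X$ of the chosen pair lie in $U$. By Lemma 2.1(b), the load carried by any set of levels is at most the volume of the edges in their sets $X$. In particular, $\mathrm{vol}(U)\ge u_p$.

By Lemma 2.1(c) and $(*)$, the edges in the sets $X$ at levels above the chosen one avoid $U\cap S$. Those at levels below it avoid $U\cap T$. Each of the two groups has volume at least $u_p/2$.

(c) Consider a split made at price $C$. Its own deletion costs at most $kC$. Killing the pairs inside $Z$ takes at most $k^2$ further deletions, each costing at most $kC$.

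We charge to this split all later cleaning in its two gadgets, which takes place at prices at most $C$. Step 1(a) deletes fewer than $k$ edges of $Z$, each of weight less than $C$. Step 1(b) pays less than $\delta C$ to lower some $\rho(A,B)$ by $\delta$. There are two gadgets, and at most $k$ choices of hub for each, counting the choice of none. By Lemma 2.2, these payments total at most $4k^3C$. The bound for Step 3 holds because all values are below $k$. □

The theorem remains valid if we withdraw pairs or levels during the sweep. Withdrawing levels of measure $\mu$ costs at most $k\mu$ in deficiency.

## 3 Vertex Connectivity

Here we prove Theorem 1.2. Take optimal lengths $x$, so that $\mathcal V=\mathsf{FLOW}$. Run one sweep with the original cuts, with $R$ the set of all nodes, and with
$$C_0=4\mathcal V,\qquad m=\lceil\log r\rceil,\qquad u_p=\frac{C_p}{4m}.$$

By Lemma 2.1, every pair starts with deficiency at least $1-\mathcal V/C_0=3/4$. By Theorem 2.4(a), it loses at most $1/4$ over all stages. So the sweep is well defined, and it kills every pair.

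**Lemma 3.1** *At most $2\mathcal V/u_p$ splits are made in stages $0,\dots,p$.*

**Proof:** Put $u=u_p$. By Theorem 2.4(b), a bag split in these stages has volume $\nu\ge u$. Its children have volume at most $\nu-u/2$ each, and at most $\nu$ together.

We show by induction that at most $\max\{0,2\nu/u-1\}$ of these splits occur in the subtree of a bag of volume $\nu$. Suppose that the bag is split.

- If both children have volume at least $u/2$, the count is at most $1+2\nu/u-2$.
- If exactly one does, the count is at most $1+2(\nu-u/2)/u-1$.
- If neither does, the count is 1.

In each case the count is at most $2\nu/u-1$. □

The prices of all splits therefore sum to at most $\sum_{p<m}2\mathcal VC_p/u_p=8m^2\mathcal V$. By Theorem 2.4(c), the total weight deleted is at most
$$O(k^3m^2)\,\mathcal V+rkC_m=O(k^3\log^2r)\cdot\mathsf{FLOW}.$$
This proves Theorem 1.2. □

Suppose now that each terminal belongs to at most $d$ pairs. In Step 2 we may kill every pair of $U$ that has even one terminal in $Z$, at a total cost of at most $dk^2C$. Hubs then never arise, so cleaning costs $O(k^2)C$ per split. The ratio becomes $O(dk^2\log^2r)$, which gives the last entry of Table 2.

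## 4 Edge Connectivity

We now prove Theorem 1.1. Throughout this section the original vertices are rigid, so terminals never lie in the middle set of a separation. The main step reduces threshold $k$ to threshold $k-1$.

**Theorem 4.1** *Let $k\ge2$, let $\epsilon=1/(40k^2)$, and let $x$ be feasible with volume $\mathcal V$. We can efficiently delete edges of weight $O(k^3\log r\log\log r)\cdot\mathcal V$ so that each pair is either dead or has no $(k-1)$-system of length at most $\epsilon$.*

Let us first deduce Theorem 1.1. We show by induction that any lengths feasible for threshold $k$ can be rounded to a solution of weight $\alpha_k\mathcal V$.

For $k=1$, the algorithm of [GVY96] takes any lengths under which all pairs are at distance at least 1, and returns a multicut of weight $O(\log r)\cdot\mathcal V$. For $k\ge2$, apply Theorem 4.1. In the remaining graph, $x/\epsilon$ is feasible for the pairs that are still alive, with threshold $k-1$. Hence
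$$\alpha_k\le O(k^3\log r\log\log r)+40k^2\alpha_{k-1},$$
and so $\alpha_k\le k^{O(k)}\log r\log\log r$. There are $k$ rounds, each taking polynomial time.

The rest of the section proves Theorem 4.1.

### 4.1 Short systems and borders

A *short system* is a $(k-1)$-system of length at most $\epsilon$. A pair is *active* if it is alive and has a short system in $H$. An inactive pair stays inactive, and we withdraw it permanently. Our goal is to leave no active pair.

A level $\theta$ of an active pair is *safe* if $H\setminus X_\theta$ contains a short system for that pair. Here $X_\theta$ comes from the original cut. Safety can be tested by minimum-cost flow, and we withdraw a level as soon as it is unsafe.

An unsafe level stays unsafe. Moreover, if $F$ is a current short system of the pair, then $X_\theta$ meets $F$ for every unsafe $\theta$. By Lemma 2.1(b), the unsafe levels of an active pair therefore have total measure at most $\epsilon$.

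Every split is now made at a safe level of an active pair. Immediately after its set $X$ is deleted, that pair still has a short system $F$. The separation has order at most $k-1$, so each path of $F$ meets $Z$ exactly once and $Z\subseteq F$. Consequently, each of the two gadgets $(W,I)$ has the following property at that moment:

$(**)$ The system $F$ contains $|W|$ edge-disjoint paths through $I$, one from each node of $W$, that end at a common rigid node of $I$.

We call $F$ the *certificate* of the split.

The algorithm will run sweeps recursively, using leaves of one sweep as roots of others. All bags thus form a single tree, whose root is the set of all nodes. Define the *border* $\partial U$ of a bag as follows. The overall root has an empty border. When $U$ is split by $(S,Z,T)$, set
$$\partial(U\cap S)=(\partial U\cap S)\cup Z,\qquad\partial(U\cap T)=(\partial U\cap T)\cup Z.$$

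The next lemma confines the cuts of a pair to a bag with a small border. The loss does not depend on the depth of the bag.

**Lemma 4.2** *Let $(s,t)$ be an active pair attached to a bag $U$ with $|\partial U|\le3k$. For every level $\theta$ outside a set of measure at most $9k\epsilon$, we can efficiently find a cut $(X,S,Z,T)$ in $H$ that satisfies $X\subseteq X_\theta\cap U$ and $|Z|\le|Y_\theta|$, and that agrees with the original cut on the surviving nodes of $U$.*

**Proof:** Number the splits above $U$, over all sweeps, in chronological order. For split $j$, let $(W_j,I_j)$ be its far gadget, $F_j$ its certificate, and $H_j$ the graph just after its set $X$ was deleted. The bag $U$ is the intersection of the near sides, and it contains $s$ and $t$.

For a node $v$ of $H$ outside $U$, let $\ell(v)$ be the largest $j$ with $v\in W_j\cup I_j$. Then $v\in\partial U$ exactly when $v\in W_{\ell(v)}$. Define *cell $j$* as the set of nodes $v\in I_j$ of $H$ with $\ell(v)=j$. The bag, the border and the cells partition the nodes of $H$.

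We claim that every neighbor $v'$ of a node $v$ in cell $j$ lies in cell $j$ or in $\partial U$. Since $v'\in W_j\cup I_j$, we have $\ell(v')\ge j$. If equality holds, the claim is clear. Otherwise $v$ lies on the near side of split $\ell(v')$. This forces $v'\in W_{\ell(v')}$, and so $v'\in\partial U$.

Let $J$ consist of the values $\ell(v)$, where $v$ ranges over the surviving border nodes and their neighbors outside $U$. Each border node is a subdivided edge and has two neighbors, so $|J|\le9k$. By the claim, a cell whose index is not in $J$ is a union of connected components of $H$.

Exclude the levels at which $X_\theta$ meets $F_j$ for some $j\in J$. They have measure at most $9k\epsilon$.

At any other level, start with the original cut and process the indices $j\in J$ in increasing order. Restrict the cut to $H_j$, and apply Lemma 2.3 to $(W_j,I_j)$ in that graph. The lemma applies because $W_j\subseteq F_j$ is disjoint from $X$.

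Each application has $\delta=0$. Indeed, $\rho(A,B)\le\min\{|A|,|B|\}$ always holds. Joining the paths of $(**)$ in pairs attains this bound without using $X$. So $|Z|$ does not increase, and afterwards $X$ avoids $W_j\cup I_j$.

Finally, restrict the cut to $H$, and move all cells with indices outside $J$ into $S$. The result is a cut with $X\subseteq U$. No step has reassigned a node of $U$. □

### 4.2 The algorithm

Put $\nu_0=\mathcal V/r$ and
$$L=4\sum_{i=1}^{\lceil\log r\rceil}\frac1i=O(\log\log r).$$
We call the procedure in Figure 2 on the set of all nodes.

---

**Input**: a bag $R$ with $|\partial R|\le3k$, and the active pairs attached to it.

1. Let $\nu=\max\{\mathrm{vol}(R),\nu_0\}$ and $C_p=4\nu/2^p$. Let $m\ge0$ be the least index with $C_m\le4\nu_0$. Put $u_p=C_p/(L(p+1))$.
2. Obtain cuts for each pair from its original cuts, using Lemma 4.2.
3. Run a sweep with root $R$, withdrawing inactive pairs and unsafe levels throughout. Whenever a new bag $U$ has $|\partial U|\le3k$ and $\mathrm{vol}(U)\le\nu/2$, declare it *frozen* and withdraw its pairs from this sweep.
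4. Recurse on every frozen bag that has an active pair.

---

Figure 2: The algorithm for Theorem 4.1.

We check that deficiencies stay positive in each sweep. By Lemma 2.1(a), we start from at least 1, and there are three losses.

- The levels excluded by Lemma 4.2 and the unsafe levels cost at most $k(9k+1)\epsilon\le1/4$.
- The term $w(X)/C_0$ costs at most $\mathrm{vol}(R)/C_0\le1/4$.
- Since $m\le\lceil\log r\rceil$, halving the prices costs at most $\sum_{p<m}1/(L(p+1))\le1/4$.

So each sweep is well defined. Every pair in it is killed, becomes inactive, or passes to a recursive call. Every split kills a pair, so there are at most $r$ splits in total. The algorithm therefore runs in polynomial time and leaves no active pair.

### 4.3 Bounding the cost

Each pair is killed at most once, so the final steps of all sweeps cost at most $r\cdot4k\nu_0=4k\mathcal V$. By Theorem 2.4(c), it remains to bound the sum of the prices of all splits.

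Fix a sweep with $m\ge1$, so that $\nu=\mathrm{vol}(R)>\nu_0$. Call a split *productive* if at least one of its children is frozen.

**Lemma 4.3** *The prices of all splits in the sweep sum to at most $16\nu$ plus twice the sum of the prices of its productive splits.*

**Proof:** Define the *size* of a bag $U$ as $|\partial U|$, plus $3k+1$ if $\mathrm{vol}(U)>\nu/2$. A leaf is frozen exactly when its size is at most $3k$. Let $\Phi$ be the sum of $\mathrm{size}(U)-3k$ over the leaves that are not frozen. Then $\Phi\ge0$ always, and initially $\Phi\le3k+1\le4k$.

At most one child of a bag has volume above $\nu/2$, and only if the parent does. So a child's size exceeds its parent's by at most $k$, and the two children's sizes sum to at most the parent's size plus $2k$. A productive split therefore raises $\Phi$ by at most $k$. Any other split lowers $\Phi$ by at least $3k-2k=k$.

It follows that the $(i+4)$-th non-productive split comes after the $i$-th productive one, and so has no greater price. The first four non-productive splits have price at most $C_0=4\nu$ each. □

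For an edge $e\in R$, define $\nu_e=\max\{\mathrm{vol}(U),\nu_0/2\}$ if $e$ lies in a frozen bag $U$ of this sweep, and $\nu_e=\nu_0/2$ otherwise. Put
$$g_e=\log(\nu/\nu_e),\qquad\Gamma=\sum_{e\in R}w_ex_eg_e.$$
We have $g_e\ge1$ for every $e\in R$, and so $\Gamma\ge\nu$.

**Lemma 4.4** *The prices of the productive splits in the sweep sum to at most $8L\Gamma$.*

**Proof:** Suppose that $U$ is split in stage $p$ into a frozen child $U_1$ and another child $U_2$. Put $D=U\setminus U_2$. By Theorem 2.4(b), $\mathrm{vol}(D)\ge u_p/2$.

Each edge of $D$ lies in $U_1$ or in no leaf of the sweep. Thus the sets $D$ of different productive splits are disjoint, and $\nu_e\le\max\{\mathrm{vol}(D),\nu_0/2\}$ for all $e\in D$. It suffices to show that
$$\sum_{e\in D}w_ex_eg_e\ge\frac{C_p}{8L}.$$

If $\mathrm{vol}(D)\ge\nu/2^{p+1}=C_p/8$, this follows from $g_e\ge1$.

Otherwise, note that $p<m$ implies $\nu_0/2<\nu/2^{p+1}$. Hence $\nu_e\le\nu/2^{p+1}$, and $g_e\ge p+1$ for all $e\in D$. The sum is then at least $(p+1)u_p/2=C_p/(2L)$. □

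By Lemmas 4.3 and 4.4, the split prices in one sweep sum to $O(L\Gamma)$. Sweeps with $m=0$ make no splits.

Now fix an edge $e$, and consider the sweeps with $m\ge1$ whose root bags contain it. These bags are nested, and the value $\nu_e$ in one such sweep equals the value $\nu$ in the next. The numbers $g_e$ therefore telescope to at most
$$\log\frac{\mathcal V}{\nu_0/2}=\log(2r).$$

So the sum of $\Gamma$ over all sweeps is at most $\mathcal V\log(2r)$. The total weight deleted is
$$O(k^3L\log r)\cdot\mathcal V=O(k^3\log r\log\log r)\cdot\mathcal V.$$
This proves Theorem 4.1, and with it Theorem 1.1. □
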